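\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Pairwise sums and products in $\Q$]{Monochromatic pairwise sums and products\\ of infinite sets in $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

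\begin{document}

\begin{abstract}
Hindman showed in 1984 that the positive integers can be finitely colored so that no infinite set has all of its pairwise sums and pairwise products in one color. Later work extended colorings of this kind to various subrings of $\Q$, but the problem remained open for $\Q$ and for $\R$. In this paper, we show that Hindman's phenomenon does not occur in these fields: every finite coloring of $\Q$ admits an infinite set whose pairwise sums and pairwise products all have the same color. The same holds in every infinite field of characteristic other than $2$. One step of the proof resembles the non-alignment principle that Bergelson and Glasscock used to compare multiplications on $\mathbb Z^d$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For a subset $B$ of a commutative ring, put
\[\SP(B)=\{x+y,\ xy \mid x,y\in B,\ x\neq y\}.\]
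By Ramsey's theorem, every finite coloring of $\N$ admits an infinite set whose pairwise sums have one color and whose pairwise products have one color. Hindman \cite{H84} proved that the two colors cannot always be made to agree: there is a finite coloring of $\N$ for which $\SP(B)$ is never monochromatic when $B$ is infinite.

It is natural to ask whether a larger ring leaves more room. Bergelson, Hindman, and Leader \cite{BHL} showed that every \emph{measurable} finite coloring of $\R$ admits an infinite set with all finite sums and products in one color, and that this fails for a coloring of the dyadic rationals. Hindman, Ivan, and Leader \cite{HIL} extended the negative result to sets of rationals whose denominators involve finitely many primes. They also found finite colorings for which $\SP(B)$ is not monochromatic when $B$ is an infinite bounded set of positive rationals of this kind, or an infinite set of positive reals bounded away from $0$ and $\infty$. They left open what happens for general sets in $\Q$ and in $\R$.

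Much more is known about finite configurations. Bergelson and Moreira \cite{BM} found monochromatic pairs $\{x+y,xy\}$ in countable fields, and Moreira \cite{Mor} found $\{x,x+y,xy\}$ in $\N$. Over $\Q$, Bowen and Sabok \cite{BS} obtained $\{x,y,x+y,xy\}$, and Alweiss \cite{Alw} obtained all sums and products from a finite set of any size. A proof of the latter statement over $\N$ has recently been announced \cite{OAI}. On the infinite side, the preprint \cite{Two} gives a positive result in $\N$ for sums and products taken across \emph{two} infinite sets. None of these results decides the problem for a single infinite set. Indeed, they have counterparts in $\N$, where the answer for a single set is negative.

\subsection{Statement of results}

Our main result settles the pairwise problem.

\begin{thmA}
Let $F$ be an infinite field whose characteristic is not $2$; for example, $F=\Q$ or $F=\R$. For every finite coloring of $F$, there is an infinite set $B\subseteq F$ such that $\SP(B)$ is monochromatic.
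\end{thmA}

We derive Theorem A from a recurrence theorem. An \emph{affine system} over $F$ is a compact metric space $X$ with an action $y\mapsto ay+t$ of the affine group of $F$ by homeomorphisms, together with a map $\iota\colon F\to X$ such that $\iota(ax+t)=a\iota(x)+t$.

\begin{thmB}
Let $(X,\iota)$ be an affine system over a countably infinite field $F$ whose characteristic is not $2$. There is a Borel probability measure $\lambda$ on $X$ with the following property. If $X=A_1\cup\dots\cup A_r$ is a clopen partition and $U$ is a clopen set with $\lambda(U)>0$, then there are infinitely many $a\in F^\times$ such that $\iota(a)\in U$ and, for some $j$,
\[\lambda\big(\{y\in U\mid y+a\in A_j \text{ and } ay\in A_j\}\big)>0.\]
\end{thmB}

The condition $\iota(a)\in U$ is what allows the theorem to be iterated. The set in Theorem A can be taken to be positive, as it is in the setting of \cite{HIL}.

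\begin{corC}
For every finite coloring of $\Q_{>0}$, there is an infinite set $B\subseteq\Q_{>0}$ such that $\SP(B)$ is monochromatic.
\end{corC}

One step of the proof resembles an argument of Bergelson and Glasscock \cite{BG}. They compare two multiplications on $\mathbb Z^d$ through their linear representations. Unless the two images are aligned, they meet in a subspace of smaller dimension, and a generic dilate for one operation then has almost nothing in common with any dilate for the other. This lets them separate notions of largeness. We show, by contrast, that sums and products \emph{cannot} be separated. A coloring that keeps $a+y$ apart from $ay$ creates a correlation between them. Writing a product $aby$ as $a\cdot by$ and as $ab\cdot y$ turns this correlation into approximate invariance along the line $\{(tb,t/b)\mid t\in F\}$. For generic $b$ these lines are not aligned with one another, and this leaves room for only very special correlations. We quote no theorem from \cite{BG}; Section \ref{sec:align} contains the non-alignment lemmas that we need.

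Several other ingredients have precedents. The use of the affine group follows \cite{BM}. The comparison of different factorizations is in the spirit of the Daboussi--K\'atai orthogonality criterion. The second half of the proof of Proposition \ref{prop:control} is inspired by the systems of arithmetic progressions in \cite{FH}. The doubling map in Section \ref{sec:B} plays the role it has in the work of Kra, Moreira, Richter, and Robertson \cite{KMRR} on infinite sumsets.

Section \ref{sec:defs} fixes notation and states the results we quote. Section \ref{sec:align} treats alignment, and Section \ref{sec:ex} gives examples that explain the shape of the argument. We construct $\lambda$ in Section \ref{sec:measure} and describe the correlations between sums and products in Section \ref{sec:decouple}. Theorem B is proved in Section \ref{sec:B}, and Theorem A and Corollary C in Section \ref{sec:A}.

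\section{Means, filters, and spectral measures}\label{sec:defs}

Until Section \ref{sec:A}, $F$ is a countably infinite field. Fix a F{\o}lner sequence $(\Phi_n)$ in $(F,+)$. We write $\Av_{t\in\Phi}$ for the average over a finite set $\Phi$.

All means on $F^\times$ below vanish on finite sets. We regard them also as means on $F$ and as Radon measures on the space $\beta F^\times$ of ultrafilters. The value of a mean $\mu$ on $\varphi$ is $\E^\mu_a\varphi(a)$. In an iterated mean the rightmost variable is averaged first, and the order matters. The convolution
\[(\mu*\mu')(\varphi)=\E^\mu_a\E^{\mu'}_b\varphi(ab)\]
is associative, affine in each variable, and weak$^*$ continuous in $\mu$. For ultrafilters we write $pq$ instead of $p*q$. A mean $\nu$ is \emph{idempotent} if $\nu*\nu=\nu$.

For $t\in F$, put $\tau_t^+(a)=a+t$ and $\tau_t^-(a)=(a^{-1}+t)^{-1}$. These maps are defined off a finite set, so they act on means and on non-principal ultrafilters. They satisfy
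\begin{equation}\label{eq:tau}
\tau_t^\pm(ab)=a\,\tau^\pm_{ta^{\mp1}}(b).
\end{equation}
A mean is \emph{$\pm$-invariant} if it is invariant under every $\tau^\pm_t$, and \emph{invariant} means $+$-invariant. By \eqref{eq:tau}, $\mu*\mu'$ is $\pm$-invariant whenever $\mu'$ is. A set is \emph{thick} if it contains an additive translate of every finite subset of $F$.

\begin{definition}\label{def:adm}
A filter $\cF$ on $F^\times$ is \emph{admissible} if
\begin{enumerate}[label=(\Roman*)]
\item it has a countable base and contains the cofinite sets;
\item for every $B\in\cF$, the set $B'=\{c\mid c^{-1}B\in\cF\}$ belongs to $\cF$;
\item for every $B\in\cF$, both $B$ and $B^{-1}$ are thick.
\end{enumerate}
A mean is \emph{carried by} $\cF$ if it gives every member of $\cF$ mass $1$. We denote by $\cM^\pm(\cF)$ the set of $\pm$-invariant means carried by $\cF$.
\end{definition}

The cofinite filter is admissible, and so is the union of an increasing sequence of admissible filters. By (II), the means carried by $\cF$ form a compact convex semigroup. In it, $\cM^+(\cF)$ and $\cM^-(\cF)$ are closed left ideals. They are non-empty by (III): take limits of averages over translates of the $\Phi_n$ that lie in members of $\cF$, or in their inverses.

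\begin{lemma}\label{lem:HJ}
If $F$ is finitely colored, $\Phi\subseteq F$ is finite, and $D\subseteq F$ is thick, then $s+d\Phi$ is monochromatic for some $s\in F$ and $d\in D$.
\end{lemma}

\begin{proof}
For every $N$, thickness gives $d_1,\dots,d_N$ all of whose non-empty subset sums lie in $D$. Color $(t_i)\in\Phi^N$ by the color of $\sum t_id_i$ and apply the Hales--Jewett theorem \cite{HJ}.
\end{proof}

We use Ellis's lemma, that a compact right topological semigroup contains an idempotent \cite[Theorem 2.5]{HS}, and the following two theorems. The first is a consequence of Zorin-Kranich's extension \cite{ZK} of Walsh's theorem \cite{Wal}, which gives convergence of polynomial multiple ergodic averages along every F{\o}lner sequence, with a limit independent of the sequence.

\begin{theorem}\label{thm:walsh}
Let $(T_t)_{t\in F}$ be a measure preserving action of $(F,+)$ on a probability space. Let $h_1,\dots,h_k$ be bounded functions, and let $p_1,\dots,p_k\colon F^d\to F$ be polynomials. All translation invariant means on $F^d$ assign the same value to the function $n\mapsto\int\prod_iT_{p_i(n)}h_i$.
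\end{theorem}

\begin{theorem}[{\cite{dLG}; see also \cite[Chapter 16]{EFHN}}]\label{thm:dLG}
Let $\Sigma$ be a semigroup of contractions of a Hilbert space which is compact in the weak operator topology. There is an orthogonal projection $R\in\Sigma$, commuting with $\Sigma$, such that $R\Sigma$ is a group with identity $R$. This group is closed under adjoints and compact in the strong operator topology.
\end{theorem}

Let $\widehat F$ be the compact dual group of $(F,+)$, with identity $1$. For $a\in F^\times$, put $(a\chi)(t)=\chi(at)$. The map $\chi\mapsto a\chi$ preserves Haar measure. For a finite complex measure $\theta$ on $\widehat F$, put $\hat\theta(t)=\int\chi(t)\,d\theta$. \emph{Wiener's lemma} says that every invariant mean of $\hat\theta$ equals $\theta(\{1\})$. Hence every invariant mean of $|\hat\theta|^2$ equals $\sum_\chi|\theta(\{\chi\})|^2$.

Let $(T_t)$ be a measure preserving action of $F$ on a standard probability space, not necessarily ergodic. Its \emph{Kronecker $\sigma$-algebra} $\cK$ is generated by the eigenfunctions, including the invariant functions. The space $L^2(\cK)$ consists of the functions with precompact orbit, and its orthogonal complement consists of those with non-atomic spectral measure.

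A \emph{frequency} is a measurable $T$-invariant map $\kappa$ from the space to $\widehat F$. We write $\kappa(t)$ for the function $y\mapsto\kappa(y)(t)$. A \emph{relative eigenfunction} is a bounded $H$ such that $T_tH=\kappa(t)H$ for all $t$, for some frequency $\kappa$. Let $\mathcal E$ be the closed span of the relative eigenfunctions. They are closed under products and conjugation, so $\mathcal E$ is the $L^2$ space of a $\sigma$-algebra. In particular, bounded functions are dense in $\mathcal E^\perp$.

For bounded $H$, put
\[C_H(t,u)=\int H\cdot T_t\bar H\cdot T_u\bar H\cdot T_{t+u}H,\]
and let $\|H\|_{U^2}^4$ be the invariant mean of $C_H$ on $F^2$. We recall why
\begin{equation}\label{eq:U2}
\|H\|_{U^2}=0\iff H\perp\mathcal E.
\end{equation}
Let $\mu_y$ be the spectral measure of $H$ in the ergodic component of $y$. The mean ergodic theorem and Wiener's lemma give $\|H\|_{U^2}^4=\int\sum_\chi\mu_y(\{\chi\})^2$. For a frequency $\kappa$, the projection of $H$ onto the vectors invariant under $t\mapsto\bar\kappa(t)T_t$ is bounded, and its squared norm is $\int\mu_y(\{\kappa(y)\})$. Since the atoms of $\mu_y$ can be enumerated by a sequence of frequencies, \eqref{eq:U2} follows.

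Finally, for finite $\Phi\subseteq F$ and $v,w\in F$, put
\[\square_\Phi(H;v,w)=\Av_{t,t',u,u'\in\Phi}C_H\big((t'-t)v,(u'-u)w\big).\]
If $A_u$ and $B_t$ are functions bounded by $1$, two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Big|\Av_{t,u\in\Phi}\int A_uB_t\,T_{tv+uw}H\Big|^4\leq\square_\Phi(H;v,w).
\end{equation}

\section{Alignment}\label{sec:align}

In this section, $\nu$ is an idempotent invariant mean and $\E=\E^\nu$. The first lemma says that a fixed measure cannot be aligned with the line $\{(tb,t/b)\}$ for a positive proportion of $b$.

\begin{lemma}\label{lem:align}
Let $\theta$ be a finite positive measure on $\widehat F^2$ with $\theta(\{1\}\times\widehat F)=0$. Then
\[\lim_{n\to\infty}\E_b\int\big|\Av_{t\in\Phi_n}\chi(tb)\chi'(t/b)\big|^2\,d\theta(\chi,\chi')=0.\]
\end{lemma}

\begin{proof}
Put $D_b(\chi,\chi')=(b\chi,b^{-1}\chi')$. For a finite measure $\eta$ on $\widehat F^2$, define $\mathcal T\eta=\E_b(D_b)_*\eta$ in the weak$^*$ sense. The operator $\mathcal T$ is positive and linear, and it preserves total mass. Also $\mathcal T^2=\mathcal T$, since $\nu$ is idempotent.

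Let $\theta^*=\mathcal T\theta$ and $L=\{(\chi,\chi')\mid\chi\chi'=1\}$. By bounded convergence, the limit in question is $\theta^*(L)$. By Wiener's lemma, the first marginal of $\theta^*$ has vanishing Fourier coefficients at all $t\neq0$. It is therefore $C$ times Haar measure, for some $C$.

Let $\theta_L$ be the restriction of $\theta^*$ to $L$. If $(\chi,\chi')\in L$, the product of the coordinates of $D_b(\chi,\chi')$ is $(b-b^{-1})\chi$. So for $b\neq\pm1$, the distribution of this product under $\theta_L$ is at most $C$ times Haar measure. The bound passes to the mean, so $\mathcal T\theta_L(L)=0$.

Suppose that $\theta^*\geq k\mathcal T\theta_L$ for some integer $k\geq0$. Since $\mathcal T\theta_L$ does not charge $L$, we have $\theta^*-k\mathcal T\theta_L\geq\theta_L$. Applying $\mathcal T$ gives $\theta^*\geq(k+1)\mathcal T\theta_L$. The inequality thus holds for every $k$, and so $\theta_L=0$.
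\end{proof}

The second lemma is an analogue for fourfold correlations.

\begin{lemma}\label{lem:poly}
For every bounded $H$, each of
\[\square_{\Phi_n}(H;1,1),\qquad\E_b\,\square_{\Phi_n}(H;b,b),\qquad\E_c\E_b\,\square_{\Phi_n}\big(H;cb,(c-c^{-1})b\big)\]
converges to $\|H\|_{U^2}^4$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We treat the third expression; the other two are simpler cases of the same argument. Fix $n$ and $c$. The image of $\nu$ under $b\mapsto cb$ is invariant, so Theorem \ref{thm:walsh} allows us to replace $b$ by $cb$ in the inner mean. The expression becomes
\[\Av_{t,t',u,u'\in\Phi_n}\E_c\E_b\,\varphi(t'-t,u'-u,c,b),\qquad\varphi(t,u,c,b)=C_H\big(tc^2b,\,u(c^2-1)b\big).\]
Every limit point of this sequence is the value at $\varphi$ of a translation invariant mean on $F^4$. By Theorem \ref{thm:walsh}, it equals $\E_c\E_b\E_t\E_u\varphi$. When $bc(c^2-1)\neq0$, we have $\E_t\E_u\varphi=\|H\|_{U^2}^4$.
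\end{proof}

\section{Examples of obstructions}\label{sec:ex}

The three observations in this section are not used in the proofs. They indicate what the proofs must accommodate. Take $F=\Q$, and suppose that $|y|$ is much larger than $|a|$.

First, the character $\chi(x)=|x|^{i}$ satisfies $\chi(a+y)\approx\chi(y)$ and $\chi(ay)=\chi(a)\chi(y)$. The sum and the product look alike to $\chi$ only when $\chi(a)$ is near $1$. For this reason we do not use a multiplicatively invariant mean. We use an idempotent one, chosen so that such characters become trivial.

Second, if $a$ and $y$ have nearly the same value $z$ under an additive character, then $a+y$ has value near $z^2$. So the sum need not resemble $y$, and recurrence alone will not do. We must steer the product into the color of the sum.

Third, for every additive character $\psi$ we have
\[\psi\big((a+y)^2\big)\,\psi(-2ay)=\psi(a^2)\,\psi(y^2).\]
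So the sum and the product need not be independent given the behavior of $a$ and $y$. This is the quadratic obstruction met by Green and Sanders \cite{GS} in finite fields. We will show that every such dependence involves the product only through a certain $\sigma$-algebra, and that on this $\sigma$-algebra the sum contributes only through its Kronecker factor.

\section{A measure that reproduces itself}\label{sec:measure}

Fix an affine system $(X,\iota)$. For a function $h$ on $X$, put $T_th(y)=h(y+t)$ and $M_ah(y)=h(ay)$. A mean $\mu$ determines a probability measure $\iota_*\mu$ on $X$, and $\iota_*(\mu*\mu')=\E^\mu_a\,a(\iota_*\mu')$.

\begin{proposition}\label{prop:measure}
There are an admissible filter $\cF$ and an idempotent $\nu\in\cM^+(\cF)$ such that $\lambda=\iota_*\nu$ has the following properties as $a$ tends to infinity along $\cF$:
\begin{enumerate}[label=(\Roman*)]
\item $a\lambda\to\lambda$ in the weak$^*$ topology;
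\item $M_ah\to Rh$ weakly in $L^2(\lambda)$ for every $h\in C(X)$, where $R$ is a conditional expectation operator that does not depend on $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: a minimal filter.} For admissible $\cF$, the set $I(\cF)=\iota_*\cM^+(\cF)$ is a non-empty closed subset of the compact metric space of probability measures on $X$. There is an admissible $\cF_0$ such that $I(\cF)=I(\cF_0)$ for every admissible $\cF\supseteq\cF_0$. Otherwise, transfinite recursion, with unions at countable limit ordinals, would produce a strictly decreasing $\omega_1$-sequence of closed sets in a second countable space.

\textbf{Step 2: a fixed measure.} Let $\mathcal P$ be the semigroup of means carried by $\cF_0$, and let $L^\pm\subseteq\cM^\pm(\cF_0)$ be minimal closed left ideals of $\mathcal P$. If $\mu'\in L^\pm$, then $L^\pm=\mathcal P*\mu'$ is convex. The continuous affine map $\mu\mapsto\mu*\mu'$ therefore has a fixed point in $L^\pm$. Its fixed points there form a closed left ideal. Hence $\mu*\mu'=\mu$ for all $\mu,\mu'\in L^\pm$.

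Choose $\nu^-\in L^-$ and $\mu\in L^+$, and put $\nu^+=\nu^-*\mu\in L^+$. Since $\mu*\nu^-\in L^-$, we obtain
\[\nu^\sigma*\nu^{\sigma'}=\nu^{\sigma'}\qquad\text{for all signs }\sigma,\sigma'.\]
Write $\E^\sigma$ for the mean $\nu^\sigma$, and put $\lambda_0=\iota_*\nu^+$. Then $\E_b^{\sigma'}b\lambda_0=\lambda_0$. For $h\in C(X)$, the function $\varphi(a)=\int M_ah\,d\lambda_0$ thus satisfies $\E_b^{\sigma'}\varphi(ab)=\varphi(a)$, and so
\[\E_a^\sigma\E_b^{\sigma'}|\varphi(ab)-\varphi(a)|^2=\E^{\sigma'}|\varphi|^2-\E^\sigma|\varphi|^2.\]
The left side is non-negative and the right side is antisymmetric in $\sigma,\sigma'$, so both vanish. If $d$ is a metric for the weak$^*$ topology, this gives
\begin{equation}\label{eq:left}
\E_a^\sigma\E_b^{\sigma'}d(ab\lambda_0,a\lambda_0)=0.
\end{equation}

It follows that $a\lambda_0$ has the same distribution $m$ under $\nu^+$ and under $\nu^-$. Every point of the support of $m$ has the form $\iota_*(p*\nu^+)$ with $p$ an ultrafilter containing $\cF_0$, so it lies in $I(\cF_0)$. Moreover, for all $t\in F$,
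\begin{equation}\label{eq:left2}
\E_a^\sigma\int d(a\lambda,a\lambda_0)\,dm(\lambda)=0,\qquad\E_a^\sigma\,d\big(\tau_t^\sigma(a)\lambda_0,a\lambda_0\big)=0.
\end{equation}
The first identity restates \eqref{eq:left}. For the second, write the variable as $ab$ using $\nu^\sigma=\nu^\sigma*\nu^\sigma$. By \eqref{eq:tau}, \eqref{eq:left}, and $\sigma$-invariance in $b$, both $\tau^\sigma_t(ab)\lambda_0$ and $ab\lambda_0$ are at mean distance zero from $a\lambda_0$.

Fix a sign $\sigma$, a set $B\in\cF_0$, a finite $\Phi\subseteq F$, and an open set $V$ with $m(V)>0$. We claim that for $m$-almost every $\lambda$ there is an $a$ such that
\begin{equation}\label{eq:window}
\tau_t^\sigma(a)\in B\quad\text{and}\quad\tau_t^\sigma(a)\lambda\in V\qquad\text{for all }t\in\Phi.
\end{equation}
Choose an open $V_0$ with $m(V_0)>0$ and closure in $V$. The set of $a$ with $a\lambda_0\in V_0$ has positive $\nu^\sigma$-mass. By \eqref{eq:left2} and $\sigma$-invariance, for every $\delta>0$ it contains an $a$ such that, for all $t\in\Phi$, we have $\tau_t^\sigma(a)\in B$ and $\int d(\tau_t^\sigma(a)\lambda,a\lambda_0)\,dm(\lambda)<\delta$. Letting $\delta\to0$ proves the claim.

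Apply the claim to countable bases of sets $B$ and $V$. We obtain one $\lambda$ in the support of $m$ for which \eqref{eq:window} can be solved for all $\sigma$, $B$, $\Phi$ and all neighborhoods $V$ of $\lambda$. Let $\cF_1$ be generated by $\cF_0$ and the sets $\{a\mid a\lambda\in V\}$, where $V$ is an open neighborhood of $\lambda$. Condition (III) of Definition \ref{def:adm} follows from \eqref{eq:window}. Condition (II) holds because $c^{-1}V$ is a neighborhood of $\lambda$ whenever $c\lambda\in V$. So $\cF_1$ is admissible, and $a\lambda\to\lambda$ along $\cF_1$.

\textbf{Step 3: removing the compact part.} Let $S$ be the set of ultrafilters containing $\cF_1$. For $p\in\beta F^\times$ and $h\in C(X)$, let $\Pi_ph$ be the weak limit in $L^2(\lambda)$ of $M_ah$ along $p$. It depends weakly continuously on $p$. For $q\in S$, the map $\Pi_q$ extends to a contraction of $L^2(\lambda)$, because $a\lambda\to\lambda$ along $q$. We have $\Pi_{aq}=\Pi_qM_a$ on $C(X)$, and hence $\Pi_{pq}=\Pi_q\Pi_p$ for $p,q\in S$.

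Apply Theorem \ref{thm:dLG} to $\Sigma=\{\Pi_p\mid p\in S\}$, and put $\Gamma=R\Sigma$. The orthogonal projection $R$ is positive and fixes constants, so it is a conditional expectation. Fix a sign $\sigma$ and write $\tau=\tau^\sigma$. We will find an entire $\tau$-orbit in $\{p\in S\mid\Pi_p=R\}$.

Choose $e\in S$ with $\Pi_e=R$, and choose $\mu\in\cM^\sigma(\cF_1)$. Let $h\in C(X)$ and $k\in L^2(\lambda)$, and put $k_q=\Pi_q^*(1-R)k$. Then
\[\int|\ip{\Pi_ph}{(1-R)k}|^2\,d(e*\mu)(p)=\lim_{a\to e}\int|\ip{M_ah}{k_q}|^2\,d\mu(q).\]
Since $L^2(\lambda)$ is separable, the quadratic form $v\mapsto\int|\ip v{k_q}|^2\,d\mu(q)$ is given by an operator of finite trace. It is therefore weakly continuous on bounded sets, and the limit is $\int|\ip{Rh}{k_q}|^2\,d\mu(q)=0$. Thus $\Pi_p\in\Gamma$ on the support of $e*\mu$, which is a $\tau$-invariant subset of $S$. Fix a point $y$ of this support.

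Let $B\in\cF_1$, let $\Phi\ni0$ be finite, let $k_1,\dots,k_l\in L^2(\lambda)$, and let $\delta>0$. Since $\Gamma$ is strongly compact, we can color the elements $s\in F$ finitely so that each $\Pi_{\tau_sy}^*k_i$ varies by at most $\delta$ on each color class. With $B'$ as in Definition \ref{def:adm}, Lemma \ref{lem:HJ} gives $s\in F$ and $c\in B'$ such that $s+c^{-\sigma}\Phi$ is monochromatic. Here $c^{-\sigma}$ means $c^{\mp1}$ when $\sigma=\pm$. Put $z=c\,\tau_sy$. By \eqref{eq:tau}, $\tau_tz=c\,\tau_{s+tc^{-\sigma}}y$. Hence, for all $t\in\Phi$, $h\in C(X)$ and $i\leq l$,
\[B\in\tau_tz,\qquad|\ip{\Pi_{\tau_tz}h-\Pi_zh}{k_i}|\leq\delta\|h\|_\infty,\qquad R\Pi_zh=\Pi_zh.\]
These conditions on $z$ are closed. By compactness, there is a $z$ such that $\tau_tz\in S$ and $\Pi_{\tau_tz}=\Pi_z\in\Gamma$ for all $t\in F$.

Choose $p\in S$ with $\Pi_z\Pi_p=R$. By \eqref{eq:tau}, $\tau_t(pz)=\lim_{a\to p}a\,\tau_{ta^{-\sigma}}z$. This ultrafilter lies in $S$ by Definition \ref{def:adm}(II), and
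\[\Pi_{\tau_t(pz)}h=\lim_{a\to p}\Pi_zM_ah=\Pi_z\Pi_ph=Rh.\]
So the $\tau$-orbit of $pz$ is as required.

Let $\cF$ be generated by $\cF_1$ and the sets
\[B(h,k,\delta)=\{a\mid|\ip{M_ah-Rh}k|<\delta\},\qquad h\in C(X),\ k\in L^2(\lambda),\ \delta>0.\]
It has a countable base by separability. The two orbits just constructed, one for each sign, give condition (III) of Definition \ref{def:adm}. If $c\in B(h,Rk,\delta)$, then $|\ip{RM_ch-Rh}k|<\delta$, and so $c^{-1}B(h,k,\delta)\in\cF$. This gives condition (II). Thus $\cF$ is admissible.

\textbf{Step 4: the mean.} By Step 1, $\lambda\in I(\cF_0)=I(\cF)$. So the compact set $\{\mu\in\cM^+(\cF)\mid\iota_*\mu=\lambda\}$ is non-empty. It is a semigroup because $a\lambda\to\lambda$ along $\cF$. Ellis's lemma provides $\nu$.
\end{proof}

Fix $\cF$, $\nu$, $\lambda$ and $R$ from now on, and write $\E=\E^\nu$. The measure $\lambda$ is $T$-invariant. We also use the product $W=X\times X$ with the diagonal action and the measure $\omega=\lambda\otimes\lambda$. It satisfies $a\omega\to\omega$ along $\cF$.

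The measures $a\lambda$ may be singular to $\lambda$, so we need a convention for $M_ah$ when $h$ is bounded but only measurable. Choose continuous $h_n\to h$ in $L^2$ with $\|h_n\|_\infty\leq\|h\|_\infty$. Since $\cF$ has a countable base, we can let $n(a)\to\infty$ so slowly along $\cF$ that $M_ah:=M_ah_{n(a)}$ satisfies
\[\limsup_{a\to\cF}\|M_ah-M_ah_n\|_2\leq\|h-h_n\|_2\qquad\text{for all }n.\]
Then $M_a$ is linear and multiplicative, and $M_aT_t=T_{t/a}M_a$, up to $L^2$ errors that tend to zero along $\cF$ for fixed functions and fixed $t$. Also $\int M_ah\to\int h$, and $M_ah\to Rh$ weakly. We use the same convention on $W$.

\begin{lemma}\label{lem:right}
If $h$ is bounded and $Rh=h$, then the spectral measure of $h$ has no atom other than $1$.
\end{lemma}

\begin{proof}
Along $\cF$, we have $M_ah\to h$ weakly and $\|M_ah\|_2\to\|h\|_2$. So $M_ah\to h$ in norm, and
\[\ip{T_th}h=\lim_{a\to\cF}\ip{T_{t/a}M_ah}{M_ah}=\lim_{a\to\cF}\ip{T_{t/a}h}h.\]
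Average over $a$ with a mean in $\cM^-(\cF)$. Wiener's lemma shows that $\ip{T_th}h$ has the same value for all $t\neq0$. The spectral measure is therefore a combination of $\delta_1$ and Haar measure.
\end{proof}

\section{Decoupling sums from products}\label{sec:decouple}

Let $\cH(W)$ be the Hilbert space obtained by separating and completing the bounded families $u=(u_a)_{a\in F^\times}$ in $L^2(\omega)$, with inner product $\ip uv=\E_a\ip{u_a}{v_a}$. The map $H\mapsto MH=(M_aH)_a$ extends to an isometry $M\colon L^2(\omega)\to\cH(W)$. Since $\E_a\|M_aH\|_1=\|H\|_1$, its adjoint $M^*$ maps families bounded by $1$ to functions bounded by $1$. Define $\cH(X)$ in the same way.

The next operator compares the factorizations $a\cdot by$ and $ab\cdot y$. For a bounded family $u$, put $(Ju)_a=M^*\big((u_{ab})_b\big)$. When $v$ is a family of bounded functions,
\begin{equation}\label{eq:J}
\ip v{Ju}=\E_a\E_b\ip{M_bv_a}{u_{ab}}.
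\end{equation}

\begin{lemma}\label{lem:J}
The map $J$ extends to an orthogonal projection of $\cH(W)$, and $JM=M$. In particular, $Ju=0$ implies $M^*u=0$.
\end{lemma}

\begin{proof}
Since $\nu$ is idempotent, $\|Ju\|^2\leq\E_a\E_b\|u_{ab}\|^2=\|u\|^2$. For $H\in C(W)$,
\[\ip{(J^2u)_a}H=\E_b\E_c\ip{u_{abc}}{M_{bc}H}=\E_b\ip{u_{ab}}{M_bH}=\ip{(Ju)_a}H.\]
An idempotent contraction is an orthogonal projection. Finally, $(JMH)_a=M^*M(M_aH)=M_aH$.
\end{proof}

In the next two results, $\mathcal E$ and frequencies refer to $(W,\omega,T)$.

\begin{proposition}\label{prop:control}
If $G\in L^\infty(\omega)$ and $H\in\mathcal E^\perp$, then $J\big((G\,T_aH)_a\big)=0$.
\end{proposition}

\begin{proof}
For $|G|\leq1$, define the contraction $A_GH=J\big((G\,T_aH)_a\big)$ on $L^2(\omega)$. Let $\mathcal N$ be the intersection of the kernels of all the $A_G$. For $H$ and $H'$ bounded by $1$, \eqref{eq:J} gives
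\begin{equation}\label{eq:AA}
\ip{A_GH'}{A_GH}=\E_a\E_b\int(M_bG\cdot\bar G)\cdot T_{a/b}M_bH'\cdot T_{ab}\bar H\,d\omega.
\end{equation}

Take $H'=H$, and let $\Phi\subseteq F$ be finite. By invariance of $\nu$, we may replace $a$ by $a+t+u$ and average over $t,u\in\Phi$. Then translate the integrand by $-u/b$. The first factor no longer depends on $t$, the second no longer depends on $u$, and the third is $T_{ab+tb+u(b-1/b)}\bar H$. By \eqref{eq:box},
\begin{equation}\label{eq:round1}
\|A_GH\|^8\leq\E_b\,\square_\Phi\big(H;b,b-b^{-1}\big).
\end{equation}

We next apply this estimate to $H^*=A_G^*A_GH$ rather than to $H$. By \eqref{eq:AA}, $|H^*|\leq1$. Replacing $a$ by $a+s$ in \eqref{eq:AA} shows that
\[\ip{H'}{T_sH^*}=\E_a\E_b\int(M_bG\cdot\bar G)\cdot T_{a/b}M_bH'\cdot T_{ab+sb}\bar H\,d\omega.\]
Take $H'=A_uB_t$ and $s=tv+uw$, where $A_u$ and $B_t$ are bounded by $1$. Averaging and using \eqref{eq:box}, we get
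\[\big|\Av_{t,u\in\Phi}\ip{A_uB_t}{T_{tv+uw}H^*}\big|^4\leq\E_b\,\square_\Phi(H;vb,wb).\]
The number $\square_\Phi(H^*;v,w)$ is an average over $t',u'\in\Phi$ of expressions of the kind on the left. Hence
\begin{equation}\label{eq:round2}
\square_\Phi(H^*;v,w)^4\leq\E_b\,\square_\Phi(H;vb,wb).
\end{equation}

Suppose now that $H\in\mathcal E^\perp$, so that $\|H\|_{U^2}=0$. Lemma \ref{lem:poly} and \eqref{eq:round2} with $v=w=1$ give $\|H^*\|_{U^2}=0$. With $(v,w)=(c,c-c^{-1})$, they give $\E_c\,\square_{\Phi_n}(H^*;c,c-c^{-1})\to0$. By \eqref{eq:U2} and \eqref{eq:round1}, $H^*\in\mathcal E^\perp\cap\mathcal N$. Bounded functions are dense in $\mathcal E^\perp$, so $A_G^*A_G$ maps all of $\mathcal E^\perp$ into $\mathcal E^\perp\cap\mathcal N$.

If $H\in\mathcal E^\perp$ is orthogonal to $\mathcal E^\perp\cap\mathcal N$, then $\|A_GH\|^2=\ip H{A_G^*A_GH}=0$ for every $G$. So $H\in\mathcal N$, and therefore $H=0$. This proves that $\mathcal E^\perp\subseteq\mathcal N$.
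\end{proof}

If $H$ is a relative eigenfunction with frequency $\kappa$, then $G\,T_aH=GH\,\kappa(a)$. We call a family $(G'\kappa(a))_a$, with $G'$ bounded and $\kappa$ a frequency, \emph{elementary}.

\begin{lemma}\label{lem:dual}
If $u$ is elementary and $V=M^*u$, then $MV$ lies in the closed span of the elementary families.
\end{lemma}

\begin{proof}
Write $u_a=G\kappa(a)$ with $|G|\leq1$. For $s\in F$, put $V_s=M^*\big((G\kappa(sa))_a\big)$, so that $V_1=V$. Idempotence of $\nu$ gives
\begin{equation}\label{eq:Vs}
\ip{V_s}H=\E_b\ip{V_{sb}}{M_bH}\qquad\text{for }H\in C(W).
\end{equation}

Let $\mathbb D$ be the closed unit disk. For each $a$, take the distribution of $(ay,G(y),a\kappa(y))$ when $y$ has distribution $\omega$, and apply $\E_a$. We obtain a probability measure on triples $(x,\gamma,\chi)\in W\times\mathbb D\times\widehat F$, under which $x$ has distribution $\omega$. Let $\pi_x$ be the conditional distribution of $\chi$ given $x$, and let $m_x$ be this distribution weighted by $\gamma$. Then $|m_x|\leq\pi_x$ and $\hat m_x(s)=V_s(x)$.

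The substitution $y\mapsto y+t/a$ preserves $\omega$ and $\kappa$ and translates $ay$ by $t$. So $x\mapsto\pi_x$ is $T$-invariant, and the atoms of $\pi_x$ can be enumerated by frequencies $\kappa_n(x)$. Write the atomic part of $m_x$ as $\sum_nc_n(x)\delta_{\kappa_n(x)}$, with $\sum_n|c_n|\leq1$, and put $v_s=\sum_nc_n\kappa_n(s)$. Wiener's lemma gives, for every $s\neq0$,
\begin{equation}\label{eq:N}
\E_b\|V_{sb}-v_{sb}\|^2=0,\qquad\E_b\|v_{sb}\|^2=N,\qquad\text{where }N=\int\sum_\chi|m_x(\{\chi\})|^2\,d\omega.
\end{equation}

Now apply $\E_b$ to the distribution of $\big(by,(c_n(y))_n,(b\kappa_n(y))_n\big)$. This gives a probability measure on triples $(x,(\gamma_n),(\chi_n))$, whose expectation we denote by $\mathbf E$. The distribution of $(c_n(y))_n$ does not depend on $b$, so the tails of the series below are uniformly small. Consider the random, purely atomic measure $\tilde m=\sum_n\gamma_n\delta_{\chi_n}$, and let $\tilde v_s$ be its Fourier coefficient at $s$. By \eqref{eq:Vs} and \eqref{eq:N}, for $s\neq0$,
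\[\mathbf E[\tilde v_s\mid x]=V_s(x),\qquad\mathbf E|\tilde v_s|^2=N.\]
Thus $\mathbf E|\tilde v_s-V_s(x)|^2=N-\|V_s\|^2$. By \eqref{eq:N}, the $\nu$-mean of this quantity over $s$ is zero. By Wiener's lemma, $\tilde m-m_x$ almost surely has no atoms. So $\tilde m$ is the atomic part of $m_x$, and in particular it is a function of $x$. Hence $\tilde v_1=V(x)$ almost surely, and $\|V\|^2=N$.

The family $v=(v_b)_b$ has $M^*v=V$ and $\|v\|^2=N=\|V\|^2$. Since $M$ is an isometry, $v=MV$.
\end{proof}

We now return to $X$. Let $\cK$ be the Kronecker $\sigma$-algebra of $(X,\lambda,T)$.

\begin{definition}\label{def:tame}
A uniformly bounded family of functions $(\psi_b)$ is \emph{tame} if for every $\delta>0$ there is an $l\in\N$ with the following property. For every finite $\Phi\subseteq F$ and all $b$ in some member of $\cF$, the set $\{T_{t/b}\psi_b\mid t\in\Phi\}$ can be divided into $l$ sets of $L^2$-diameter at most $\delta$.
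\end{definition}

Products, tensor products and conjugates of tame families are tame. So the families $(f\psi_b)_b$, with $f\in L^\infty(\lambda)$ and $\psi$ tame, span an algebra $\mathcal A$ which is closed under conjugation. By polynomial approximation, its closure $\overline{\mathcal A}$ in $\cH(X)$ is closed under taking the modulus. Since $M|h|=|Mh|$, the closed subspace $M^{-1}(\overline{\mathcal A})$ of $L^2(\lambda)$ contains the constants and is closed under conjugation and modulus. Hence
\[M^{-1}(\overline{\mathcal A})=L^2(\cS)\]
for a $\sigma$-algebra $\cS$. If $h$ is bounded and $\cK$-measurable, then $Mh$ is tame, because $\|T_{t/b}M_bh-T_{t'/b}M_bh\|\to\|T_th-T_{t'}h\|$ along $\cF$. Thus $\cK\subseteq\cS$.

Let $\rho$ be the probability measure on $X^4$ obtained by applying $\E_a$ to the distribution of $(\iota(a),y,y+a,ay)$, where $y$ has distribution $\lambda$. All four of its marginals equal $\lambda$. By $L^2$ approximation,
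\begin{equation}\label{eq:rho}
\int g\otimes k\otimes h_1\otimes h_2\,d\rho=\E_a\,g(\iota(a))\int k\cdot T_ah_1\cdot M_ah_2\,d\lambda
\end{equation}
for continuous $g$ and bounded measurable $k,h_1,h_2$.

\begin{proposition}\label{prop:decouple}
The integral \eqref{eq:rho} vanishes in each of the following cases:
\begin{enumerate}[label=(\Roman*)]
\item $h_2\perp L^2(\cS)$;
\item $h_1\in L^2(\cS)$ and $h_1\perp L^2(\cK)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that all functions are bounded by $1$, and we may replace $h_2$ by $\bar h_2$. Put $G=k\otimes\bar k$, $H_i=h_i\otimes\bar h_i$, and $u=(G\,T_aH_1)_a$. The squared modulus of the integral is at most
\[\E_a|\ip{k\,T_ah_1}{M_ah_2}|^2=\ip u{MH_2}.\]
Let $u'$ be obtained from $u$ by replacing $H_1$ with its projection onto $\mathcal E$. Then $u'$ lies in the closed span of the elementary families. By Proposition \ref{prop:control} and Lemma \ref{lem:J}, $Ju=Ju'$ and $M^*u=M^*u'$.

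\textbf{Case (I).} It suffices to show that $\ip V{H_2}=0$ whenever $V=M^*v$ with $v$ elementary. We have $\ip V{H_2}=\ip f{h_2}$, where
\[f(x)=\int V(x,x')h_2(x')\,d\lambda(x').\]So we need only show that $f\in L^2(\cS)$. In $\cH(X)$,
\[Mf=\Big(y\mapsto\int M_bV(y,y')\,M_bh_2(y')\,d\lambda(y')\Big)_b.\]
Indeed, this is clear when $V$ is a tensor product, and both sides depend linearly and continuously on $V$.

By Lemma \ref{lem:dual}, $MV$ is a limit of linear combinations of families $\big((f_1\otimes f_2)\kappa(b)\big)_b$, with $f_1,f_2$ bounded and $\kappa$ a frequency on $W$. Hence $Mf$ is a limit of linear combinations of families $(f_1\psi_b)_b$. Here $\psi_b$ is the image of $f_2M_bh_2$ under the integral operator with kernel $\kappa(b)$. This operator has Hilbert--Schmidt norm $1$, and it commutes with $T$ because its kernel is $T$-invariant. The image of a fixed ball under such an operator is covered by a number of $\delta$-balls that does not depend on the operator. So $\psi$ is tame, and $f\in L^2(\cS)$.

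\textbf{Case (II).} Since $\|Ju\|^2=\ip u{Ju'}$, it suffices to show that $\ip u{Jv}=0$ for every elementary $v=(G'\kappa(a))_a$ with $|G'|\leq1$. By splitting $W$ into countably many invariant sets, we may assume that $G'$ is supported on an invariant set $\Omega$ on which $\kappa$ is either constant or has a non-atomic distribution.

For a family $\Psi$ on $W$, put
\[\Delta_n(\Psi)=\E_b\big\|1_\Omega\Av_{t\in\Phi_n}\bar\kappa(tb)\,T_{t/b}\Psi_b\big\|_2.\]
In \eqref{eq:J}, replace $a$ by $a+t$ and average over $t\in\Phi_n$. Since $\kappa$ and $\Omega$ are invariant, this gives $|\ip u{Jv}|\leq\Delta_n(MH_1)$. We show that the right side tends to zero.

Suppose that $\kappa$ equals a fixed character $\chi$ on $\Omega$. Expanding the square gives
\[\Delta_n(MH_1)^2\leq\Av_{t,t'\in\Phi_n}\ip{T_tH_1}{T_{t'}H_1}\ \E_b\,\bar\chi\big((t-t')b\big).\]
If $\chi\neq1$, only the terms with $t=t'$ remain, and the bound is at most $1/|\Phi_n|$. If $\chi=1$, the bound is $\Av_{t,t'}|\ip{T_th_1}{T_{t'}h_1}|^2$. This tends to zero because $h_1$ has a non-atomic spectral measure.

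Suppose that the distribution of $\kappa$ on $\Omega$ is non-atomic. The seminorms $\Delta_n$ are bounded by the seminorm $\Psi\mapsto\E_b\|\Psi_b\|_2$. Since $h_1\in L^2(\cS)$, the family $MH_1$ is a limit in this seminorm of sums of families $(H\psi_b)_b$, with $H$ bounded on $W$ and $\psi$ tame. It suffices to treat one such family, with $H$ and $\psi$ bounded by $1$.

Put $H'=1_\Omega H$ and $U_{t,b}=\bar\kappa(tb)T_{t/b}$. Given $\delta>0$, take $l$ as in Definition \ref{def:tame}. For $b$ in a member of $\cF$, divide $\Phi_n$ into $l$ sets $C$, on each of which $T_{t/b}\psi_b$ is within $\delta$ of a single function bounded by $1$. For each $C$,
\[\|\Av_{t\in\Phi_n}1_C(t)U_{t,b}H'\|_2^4\leq\Av_{t,t'\in\Phi_n}|\ip{U_{t,b}H'}{U_{t',b}H'}|^2.\]
Consequently,
\begin{equation}\label{eq:tamebound}
\Delta_n\big((H\psi_b)_b\big)\leq\delta+l\Big(\E_b\Av_{t,t'\in\Phi_n}|\ip{U_{t-t',b}H'}{H'}|^2\Big)^{1/4}.
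\end{equation}
Let $\theta_0$ be the spectral measure of $H'$ for the unitary representation $(s,s')\mapsto\bar\kappa(s)T_{s'}$ of $F^2$. Its first marginal is the image of $|H'|^2\omega$ under $\bar\kappa$, and so is non-atomic. Let $\theta$ be the convolution of $\theta_0$ with its reflection. Then $\theta(\{1\}\times\widehat F)=0$, and the quantity in parentheses in \eqref{eq:tamebound} is
\[\E_b\int\big|\Av_{t\in\Phi_n}\chi(tb)\chi'(t/b)\big|^2\,d\theta.\]
It tends to zero by Lemma \ref{lem:align}. Since $\delta$ was arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

We keep the notation of the last two sections and assume that the characteristic of $F$ is not $2$. Let $P$ be the conditional expectation onto $\cK$. We begin with the one place where this assumption is used.

\begin{lemma}\label{lem:diagonal}
Let $\mathcal D$ be a finite measurable partition of $X$, and let $U$ be clopen with $\lambda(U)>0$. Then
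\[\sum_{D\in\mathcal D}\E_a\,1_U(\iota(a))\int1_U\cdot T_aP1_D\cdot R1_D\,d\lambda>0.\]
\end{lemma}

\begin{proof}
The eigenvalues of $(X,\lambda,T)$ generate a countable subgroup of $\widehat F$. Let $Z$ be its compact dual, and let $j\colon F\to Z$ be the natural homomorphism, which has dense image. Since $2F=F$, the map $z\mapsto2z$ is onto. It therefore preserves the Haar measure $dz$.

Let $\tilde\lambda$ be the distribution of $(\iota(a),j(a))$ on $X\times Z$ under $\nu$. It is invariant under $(y,z)\mapsto(y+t,z+j(t))$, and its marginals are $\lambda$ and $dz$. Let $\xi$ be a map from $X\times Z$ to a standard space that generates the invariant $\sigma$-algebra. Put $q_D=R1_D$, and let $q=(q_D)_{D\in\mathcal D}$.

We claim that $z$ is independent of $(q,\xi)$. Let $h$ be a polynomial in the $q_D$, so that $Rh=h$. Let $\varphi$ be a bounded function of $\xi$, and let $\chi$ be a non-trivial character of $Z$. The function $\varphi\chi$ is an eigenfunction with non-trivial eigenvalue, so it is orthogonal to $h$ by Lemma \ref{lem:right}. This proves the claim.

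Every eigenfunction of $X$ is the product of a character of $Z$ and a function of $\xi$. So we can write $P1_D=p_D(\xi,z)$ with $0\leq p_D\leq1$, and then $T_aP1_D=p_D(\xi,z+j(a))$. Let $w(z)$ be the conditional probability of $\{y\in U\}$ given $z$. The function
\[z'\mapsto\int1_U\,q_D\,p_D(\xi,z+z')\,d\tilde\lambda\]
is continuous, and the $D$-th term of the sum in the lemma is its integral against $w(z')\,dz'$. Substituting $z'=z+u$, we see that the whole sum equals $\int_Z\Theta(u)\,du$, where
\[\Theta(u)=\int1_U(y)\,w(z+u)\sum_Dq_D(y)\,p_D(\xi,2z+u)\,d\tilde\lambda(y,z).\]
The pairs $(\xi,2z)$ and $(\xi,z)$ have the same product distribution, and translation by $u$ is continuous in $L^2$. So the non-negative function $\Theta$ is continuous, and it suffices to show that $\Theta(0)>0$.

A conditional expectation of $1_D$ is positive almost everywhere on $D$. Hence $\sum_Dq_D\,p_D(\xi,z)>0$ almost everywhere. By the claim, $(q,\xi,2z)$ has the same distribution as $(q,\xi,z)$. Therefore $\sum_Dq_D\,p_D(\xi,2z)>0$ almost everywhere as well. Finally, $w(z)>0$ almost everywhere on $\{y\in U\}$, which has positive measure. Thus $\Theta(0)>0$.
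\end{proof}

\begin{proof}[Proof of Theorem B]
We show that $\rho(U\times U\times A_j\times A_j)>0$ for some $j$. This suffices by \eqref{eq:rho}, because $\nu$ vanishes on finite sets.

Suppose that all of these measures are zero. Let $e_j$ be the conditional expectation of $1_{A_j}$ given $\cS$, and let $B_j=\{e_j>0\}$. Then $A_j\subseteq B_j$ up to a $\lambda$-null set. By Proposition \ref{prop:decouple}(I),
\[\int1_U\otimes1_U\otimes1_{A_j}\otimes e_j\,d\rho=0,\]
and so $\rho(U\times U\times A_j\times B_j)=0$.

Let $\mathcal D$ be the partition generated by the sets $B_j$; it is $\cS$-measurable. Up to a null set, each $D\in\mathcal D$ is covered by those $A_j$ for which $D\subseteq B_j$. Hence
\begin{equation}\label{eq:zero}
\rho(U\times U\times D\times D)=0\qquad\text{for every }D\in\mathcal D.
\end{equation}

Since $\cK\subseteq\cS$, Proposition \ref{prop:decouple}(II) applies to $h_1=1_D-P1_D$. It gives
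\[\rho(U\times U\times D\times D)=\E_a\,1_U(\iota(a))\int1_U\cdot T_aP1_D\cdot M_a1_D\,d\lambda.\]
The functions $1_U\,T_aP1_D$ form a precompact subset of $L^2(\lambda)$, and $M_a1_D\to R1_D$ weakly along $\cF$. So we may replace $M_a1_D$ by $R1_D$ on the right. By Lemma \ref{lem:diagonal}, the sum over $D$ is then positive. This contradicts \eqref{eq:zero}.
\end{proof}

\section{Proofs of Theorem A and Corollary C}\label{sec:A}

\begin{proof}[Proof of Theorem A]
By passing to a subfield, we may assume that $F$ is countably infinite. Let $f\colon F\to\{1,\dots,r\}$ be the coloring, and let $X$ be the space of all functions from the affine group of $F$ to $\{1,\dots,r\}$. The group acts by $(g'y)(g)=y(gg')$, and $\iota(x)(g)=f(gx)$ makes $X$ an affine system. Put $A_j=\{y\mid y(\mathrm{id})=j\}$. Then $\iota(x)\in A_j$ exactly when $f(x)=j$.

Let $\lambda$ be given by Theorem B, and put $U_0=X$. Suppose that $U_{n-1}$ is clopen with $\lambda(U_{n-1})>0$. By Theorem B, there are $x_n\notin\{x_1,\dots,x_{n-1}\}$ and a color $j_n$ such that $\iota(x_n)\in U_{n-1}$ and the clopen set
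\[U_n=\{y\in U_{n-1}\mid y+x_n\in A_{j_n}\text{ and }x_ny\in A_{j_n}\}\]
has positive measure. If $m>n$, then $\iota(x_m)\in U_n$, and so
\[f(x_n+x_m)=f(x_nx_m)=j_n.\]
Choose a color $j$ with $j_n=j$ for infinitely many $n$, and let $B=\{x_n\mid j_n=j\}$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Give the non-positive rationals a new color, and let $B$ be given by Theorem A. Two elements of $B$ have a positive product, so the color of $\SP(B)$ is not the new one. All pairwise products are then positive, so the elements of $B$ have a common sign. All pairwise sums are positive too, so $B\subseteq\Q_{>0}$.
\end{proof}

Theorem A makes no assertion about the color of the elements of $B$ themselves, or about sums and products of three or more of them. We also leave open whether it holds in every infinite field of characteristic $2$. Sections \ref{sec:align}, \ref{sec:measure} and \ref{sec:decouple} remain valid there, but the doubling map in Lemma \ref{lem:diagonal} is identically zero.

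\end{document}
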